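\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Nf}{\mathbf N}

\begin{document}

\title{Kouvidakis' Conjecture and Seshadri Constants on Symmetric Squares}
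\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the nef cone of the symmetric square of a very general complex curve of genus $5$, $6$, $7$ or $8$. Kouvidakis' Conjecture describes this cone in every genus $g \geqslant 4$, and these four genera are the ones that remained open after the recent proof of Nagata's Conjecture. We also complete the proof of a stronger conjecture of Ross on Seshadri constants of symmetric squares. Both results come from a nefness criterion for classes with two different multiplicities on a very general principally polarized abelian surface.
\end{abstract}

\maketitle

\section{Introduction} \label{sec.intro}

Let $C$ be a smooth complex projective curve of genus $g$, let $C^{(2)}$ be its symmetric square, let $x \in N^1(C^{(2)})_\RR$ be the class of the curve $p + C$ for $p \in C$, and let $\delta$ be the class of the diagonal. For a real number $s$, set $L_s = (s+1)x - \delta/2$, and let
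$$\tau(C) = \min\{s \geqslant 0 \mid L_s \text{ is nef}\}.$$
When $C$ is very general and $g \geqslant 2$, the classes $x$ and $\delta$ span $N^1(C^{(2)})_\RR$, and one edge of the nef cone is orthogonal to the diagonal. The number $\tau(C)$ gives the other edge. Since $L_s^2 = s^2 - g$, we always have $\tau(C) \geqslant \sqrt g$. The expectation that equality holds goes back to Kouvidakis \cite{Kou93}. We state it as in \cite[Conjecture 1.1]{Ross07}.

\begin{conjecture}[Kouvidakis] \label{conj.K}
Let $C$ be a very general curve of genus $g \geqslant 4$. Then
\begin{equation} \tag{K}
\tau(C) = \sqrt g.
\end{equation}
\end{conjecture}

The bound on the genus is necessary, as $\tau(C) = 2$ in genus $2$ and $\tau(C) = 9/5$ in genus $3$. Kouvidakis \cite{Kou93} proved the conjecture when $g$ is a perfect square. Ciliberto and Kouvidakis \cite{CK99} showed that for $g \geqslant 9$ it follows from Nagata's Conjecture on plane curves. Ross \cite[Conjecture 1.3]{Ross07} later proposed the following statement, and proved that it implies Conjecture \ref{conj.K}. Here $\varepsilon_m(S,L)$ denotes the Seshadri constant of a nef class $L$ at $m$ very general points of a surface $S$.

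\begin{conjecture}[Ross] \label{conj.R}
Let $g \geqslant 5$ and let $D$ be a very general curve of genus $g-1$. Then
\begin{equation} \tag{R}
\varepsilon_1\big(D^{(2)}, L_{\sqrt g}\big) = 1.
\end{equation}
\end{conjecture}

Nagata's Conjecture was recently proved by OpenAI \cite{OAI26}; see \cite{Tev26, Bru26, Ito26} for expositions and extensions. As a consequence, both conjectures hold for $g \geqslant 9$. The reduction to the plane cannot settle the range $5 \leqslant g \leqslant 8$, because Nagata's inequality is false for that many points. In this range, Ross \cite{Ross07} and Bastianelli \cite{Bas09, Bas12} obtained upper bounds for $\tau(C)$. The best ones that we know of are $9/4$, $32/13$, $77/29$ and $17/6$, for $g = 5, 6, 7$ and $8$ respectively.

In this paper we settle these four cases, which completes the proof of both conjectures.

\medskip

\noindent\textbf{Theorems \ref{thm.main} and \ref{thm.Seshadri}.} Let $g \geqslant 4$.
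\begin{enumerate}
\item If $C$ is a very general curve of genus $g$, then $\tau(C) = \sqrt g$.
\item If $D$ is a very general curve of genus $h$, where $2 \leqslant h < g$, then $L_{\sqrt g}$ is nef on $D^{(2)}$ and
$$\varepsilon_{g-h}\big(D^{(2)}, L_{\sqrt g}\big) = 1.$$
\end{enumerate}

\medskip

The new content is the range $5 \leqslant g \leqslant 8$, where our proof does not use Nagata's inequality. For $g \geqslant 10$ we quote \cite{OAI26}.

Ciliberto and Kouvidakis degenerate $C$ to a rational curve with $g$ nodes. We stop instead at a curve of geometric genus $2$. The symmetric square of its normalization is an abelian surface blown up at one point. If we treat that point on the same footing as the $g-2$ points coming from the nodes, the polarization becomes a multiple of the theta class. The price is that two different multiplicities appear, in an irrational ratio. Our main technical result handles such classes.

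\medskip

\noindent\textbf{Theorem \ref{thm.abelian}.} Let $r_1, r_2$ be positive integers, and let $\mu_1, \mu_2 \in (0,1)$ satisfy $r_1\mu_1^2 + r_2\mu_2^2 = 2$. Suppose that there are $\alpha_1, \alpha_2 > 0$ with $\alpha_1 + \alpha_2 < 1$ such that each $\alpha_i$ is congruent modulo $\ZZ$ to $r_i\mu_i$ or to $r_i\mu_i^2 - r_i\mu_i$. Then, on the blow-up of a very general principally polarized abelian surface $(J,\Theta)$ at $r_1+r_2$ very general points, the class
$$\Theta - \mu_1 \sum_{k=1}^{r_1} E_{1,k} - \mu_2 \sum_{k=1}^{r_2} E_{2,k}$$
is nef.

\medskip

The proof of Theorem \ref{thm.abelian} builds on the method of \cite{OAI26}. One passes to the normal bundle of a curve and lets the curve degenerate. The result is a space of Laurent polynomials supported in a triangle, and the shear of this triangle can be tuned. Bruce \cite{Bru26} obtained such bounds on exponents from a semistable model whose dual graph is a cycle. A cycle provides one real parameter, which is enough for one multiplicity. For two multiplicities, we degenerate the theta divisor so that its dual graph consists of three paths joining two vertices, and we send the two groups of points to different paths. The lengths of the paths then control two shears at once, and a minimum principle shows that every section is constrained by at least one of the two triangles. The shears that can be reached in this way are those with $\alpha_1, \alpha_2 > 0$ and $\alpha_1 + \alpha_2 < 1$, and this is enough for all four genera.

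We work over $\CC$, and we use the same symbol for a class and for its pullback to a blow-up.

\section{Kouvidakis' Conjecture for very general curves} \label{sec.K}

This section is devoted to the proof of Conjecture \ref{conj.K}. On the symmetric square of a curve of genus $h$, we have $x^2 = 1$, $x \cdot \delta = 2$ and $\delta^2 = 4-4h$, and the class $x$ is ample. If $L$ is a nef class on a smooth projective surface $S$, then $\varepsilon_m(S,L)$ is the largest $\varepsilon$ such that $L - \varepsilon(E_1 + \dots + E_m)$ is nef on the blow-up of $S$ at $m$ very general points. We also recall that, in a smooth projective family over an irreducible base, a real class that is nef on one fiber is nef on a very general fiber (cf. \cite[Proposition 1.4.14]{Laz04}).

For integers $0 \leqslant h \leqslant g$ with $g \geqslant 1$, consider the following assertion.

\medskip

\noindent $\Nf(h,g)$: \emph{for a very general curve $D$ of genus $h$, the class $L_{\sqrt g} - E_1 - \dots - E_{g-h}$ is nef on the blow-up of $D^{(2)}$ at $g-h$ very general points.}

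\medskip

The class in question has self-intersection zero, and Conjecture \ref{conj.K} is the assertion $\Nf(g,g)$. We first show that it is enough to prove $\Nf(h,g)$ for a single value of $h$. This rests on the following result of Ross, which is the case $a = s$, $b = 1$ of the cited theorems.

\begin{theorem}[{\cite[Theorems 1.2 and 1.6]{Ross07}}] \label{thm.Ross}
Let $D$ be a smooth curve of genus $h$, let $m \geqslant 0$ be an integer, and let $s > \tau(D)$ be a real number such that $\varepsilon_{m+1}(D^{(2)}, L_s) \geqslant 1$. Then, for a very general curve $C$ of genus $h+1$, the class $L_s$ is nef on $C^{(2)}$. If $m \geqslant 1$, then moreover $\varepsilon_m(C^{(2)}, L_s) \geqslant 1$.
\end{theorem}

\begin{lemma} \label{lem.reduction}
If $0 \leqslant h < g$, then $\Nf(h,g)$ implies $\Nf(h+1,g)$.
\end{lemma}

\begin{proof}
Let $D$ be as in $\Nf(h,g)$. Pushing forward to $D^{(2)}$ shows that $L_{\sqrt g}$ is nef, so $\tau(D) \leqslant \sqrt g$. Let $s = \sqrt g + 1/n$, where $n$ is a positive integer. Then $s > \tau(D)$. Since $L_s - L_{\sqrt g} = x/n$ is nef, we also have $\varepsilon_{g-h}(D^{(2)}, L_s) \geqslant 1$.

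By Theorem \ref{thm.Ross}, the class $L_s - E_1 - \dots - E_{g-h-1}$ is nef for a very general curve of genus $h+1$ and very general points. There are only countably many $n$, so a very general choice works for all of them. Now let $n \to \infty$.
\end{proof}

We shall apply Lemma \ref{lem.reduction} starting from $h = 2$. Let $D$ be a curve of genus $2$. The Abel--Jacobi map $D^{(2)} \to \Pic^2(D)$ is the blow-up of the point $[\omega_D]$. Its exceptional curve $E_0$ is the canonical pencil, of class $2x - \delta/2$. The curve $p+D$ maps isomorphically onto a theta divisor through $[\omega_D]$, so the theta class pulls back to $\Theta = x + E_0 = 3x - \delta/2$. Therefore,
\begin{equation} \label{eq.genus2}
L_s = (s-1)\Theta - (s-2)E_0.
\end{equation}
Thus, $\Nf(2,g)$ is a statement about points of two different multiplicities on an abelian surface.

The next three lemmas bound such multiplicities, first for Laurent polynomials, then on the tangent bundle of $D$, and finally on the abelian surface. The first is a version of the triangle estimate of \cite{OAI26}, for which we give a direct proof.

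\begin{lemma}[{Compare with \cite[Section 2]{Tev26}}] \label{lem.triangle}
Let $W \geqslant b > 0$ be real numbers and let $N, r$ be positive integers. Let $f \in \CC[z^{\pm 1}, w]$ be nonzero, and suppose that every monomial $z^u w^j$ of $f$ satisfies
$$0 \leqslant j \leqslant N \quad \text{and} \quad (W-b)j \leqslant u \leqslant Wj.$$
If $f$ has multiplicity at least $m$ at each of the points $(z,w) = (1,1), (2,1), \dots, (r,1)$, then
$$m \leqslant N \max\left\{ \frac{W}{r}, \frac{b}{W} \right\}.$$
\end{lemma}

\begin{proof}
Let $e$ be the largest integer such that $(w-1)^e$ divides $f$, and write $f = \sum_u z^u f_u(w)$. Fix $u$ with $f_u \neq 0$, and let $j_-$ and $j_+$ be the least and the greatest exponent in $f_u$. As $(w-1)^e$ divides $f_u$, we have $j_- \leqslant j_+ - e$. Hence,
$$(W-b)j_+ \leqslant u \leqslant W j_- \leqslant W(j_+ - e).$$
Comparing the two ends gives $j_+ \geqslant We/b$. Since also $j_+ \leqslant N$ and $W - b \geqslant 0$, we obtain
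$$\frac{(W-b)We}{b} \leqslant u \leqslant W(N-e).$$
This interval does not depend on $u$, and its length is $WN - W^2e/b$. In particular, $0 \leqslant e \leqslant Nb/W$.

The restriction of $f/(w-1)^e$ to the line $w = 1$ is a nonzero Laurent polynomial in $z$ with exponents in this interval. It vanishes to order at least $m-e$ at $z = 1, \dots, r$. It follows that $r(m-e) \leqslant WN - W^2e/b$, that is,
$$m \leqslant e + \frac{1}{r}\left(WN - \frac{W^2e}{b}\right).$$
The right hand side is an affine function of $e$. It equals $NW/r$ at $e = 0$ and $Nb/W$ at $e = Nb/W$, which gives the stated bound.
\end{proof}

For a smooth curve $D$, let $T_D$ be the total space of its tangent bundle, and let $T_D^\times$ be the complement of the zero section. A section of $\omega_D^j$ is a function on $T_D$ that is homogeneous of degree $j$ on the fibers. In this way, we regard
$$R_N(D) = \bigoplus_{j=0}^N H^0(D, \omega_D^j)$$
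as a space of functions on $T_D$.

\begin{lemma} \label{lem.graph}
Let $r_1, r_2$ be positive integers. Let $b_1, b_2, \alpha_1, \alpha_2$ be positive rational numbers with $b_1 + b_2 = 2$ and $\alpha_1 + \alpha_2 < 1$. For $i = 1,2$, let $W_i \geqslant b_i$ be congruent modulo $\ZZ$ to $\alpha_i$ or to $b_i - \alpha_i$. Let $N, m_1, m_2$ be positive integers such that
\begin{equation} \label{eq.toolarge}
m_i > N \max\left\{ \frac{W_i}{r_i}, \frac{b_i}{W_i} \right\} \quad \text{for } i = 1,2.
\end{equation}
Then there exist a smooth complex curve $D$ of genus $2$ and distinct points $P_{i,k} \in T_D^\times$, for $i = 1,2$ and $1 \leqslant k \leqslant r_i$, such that no nonzero element of $R_N(D)$ has multiplicity at least $m_i$ at $P_{i,k}$ for all $i$ and $k$.
\end{lemma}

\begin{proof}
Let $A = \CC[[t]]$ and $K = \CC((t))$. The conclusion asserts that a certain linear map is injective, and this is preserved by extension of scalars. The algebraic closure of $K$ is isomorphic to $\CC$ as an abstract field. Thus, it suffices to find the curve and the points over $K$.

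\smallskip
\emph{Step 1: the curve.} Set $\alpha_3 = 1 - \alpha_1 - \alpha_2$ and $b_3 = 0$. Choose a positive integer $M$ such that $M\alpha_i$, $Mb_i$ and
$$n_i = \frac{M(1+b_i)}{\alpha_i}$$
are integers for $i = 1,2,3$. Since $\alpha_i < 1$, the integer $l_i = n_i - M$ satisfies $0 < l_i < n_i$.

Consider the double cover of $\PP^1_A$ given by
$$Y^2 = \prod_{i=1}^3 \big( (X-i)^2 - t^{n_i} \big).$$
Its generic fiber $D$ is a smooth curve of genus $2$. Its special fiber consists of two smooth rational curves $V_+$ and $V_-$ meeting at three points. At the $i$-th of these, the total space is formally isomorphic to $y_1y_2 = t^{n_i}$, and it is regular elsewhere.

Let $\cD$ be the minimal resolution. The special fiber of $\cD$ is reduced and nodal, and its components are smooth rational curves. Its dual graph is the union of three paths
$$V_+ = Z_{i,0},\ Z_{i,1},\ \dots,\ Z_{i,n_i} = V_- \qquad (i = 1,2,3).$$
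The relative dualizing sheaf $\omega = \omega_{\cD/A}$ has degree $1$ on $V_+$ and on $V_-$, and degree $0$ on every other component. For $i = 1,2$, we write $Z_i = Z_{i,l_i}$.

For a function $\phi$ on the set of components, put
$$\Delta\phi(V) = \sum_{V'} \big(\phi(V') - \phi(V)\big),$$
where $V'$ runs over the neighbors of $V$ in the dual graph. Define
$$\psi(Z_{i,l}) = \alpha_i l - b_i \max\{0,\, l - l_i\}.$$
This is well defined, since each of the three paths gives $\psi(V_+) = 0$ and $\psi(V_-) = \alpha_i n_i - b_i M = M$. We have $\Delta\psi(V_+) = \sum_i \alpha_i = 1$ and $\Delta\psi(V_-) = \sum_i (b_i - \alpha_i) = 1$. Along the paths, the slope of $\psi$ changes only at $Z_1$ and $Z_2$. Hence,
\begin{equation} \label{eq.psi}
\Delta\psi(V) = \deg \omega|_V \quad \text{for all } V \neq Z_1, Z_2.
\end{equation}
Note also that $c_i = \psi(Z_i) = M(1 + b_i - \alpha_i)$ is an integer.

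\smallskip
\emph{Step 2: the points.} Let $\cT = \Spec_{\cD} \bigoplus_{j \geqslant 0} \omega^j$, whose generic fiber is $T_D$. For $i = 1,2$, let $\cT_i \subseteq \cT$ be the open set obtained by removing the preimages of all components other than $Z_i$. It is smooth over $A$, and its generic fiber is still $T_D$.

Choose a coordinate $z$ on $Z_i$ such that $Z_i$ meets $Z_{i,l_i-1}$ at $z = 0$ and $Z_{i,l_i+1}$ at $z = \infty$. Choose a generator $w$ of the trivial bundle $\omega|_{Z_i}$. The special fiber of $\cT_i$ is then $\Spec \CC[z^{\pm1}, w]$. By hypothesis, there is an integer $q$ such that $W_i = b_i - \alpha_i + q$ or $W_i = \alpha_i + q$. Set $(z', w') = (z, z^{-q}w)$ in the first case, and $(z', w') = (z^{-1}, z^q w)$ in the second. In both cases, if we write $z^u w^j = (z')^{u'} (w')^j$, then
\begin{equation} \label{eq.window}
-\alpha_i j \leqslant u \leqslant (b_i - \alpha_i) j \quad \Longleftrightarrow \quad (W_i - b_i) j \leqslant u' \leqslant W_i j.
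\end{equation}

For $1 \leqslant k \leqslant r_i$, use Hensel's lemma to lift the point $(z', w') = (k, 1)$ to a section $\xi_{i,k} \in \cT_i(A)$. Let
$$P_{i,k} = t^{-c_i} \cdot \xi_{i,k} \in T_D^\times(K),$$
where the dot denotes scalar multiplication in the fibers. These points are distinct, because their images in $\cD$ have distinct reductions.

\smallskip
\emph{Step 3: a minimum principle.} Suppose that a nonzero element $F = \sum_{j=0}^N \eta_j$ of $R_N(D)$ has multiplicity at least $m_i$ at every $P_{i,k}$. From now on, we consider only those $j$ for which $\eta_j \neq 0$. As a rational section of $\omega^j$ on $\cD$, the form $\eta_j$ has divisor
$$H_j + \sum_V o_j(V)\, V,$$
where $H_j$ is effective and horizontal, and $o_j(V) \in \ZZ$. Intersecting with a component $V$, we get
$$j \deg \omega|_V = H_j \cdot V + \Delta o_j(V) \geqslant \Delta o_j(V).$$
By \eqref{eq.psi}, the function $\phi_j = o_j - j\psi$ satisfies $\Delta\phi_j(V) \leqslant 0$ for all $V \neq Z_1, Z_2$. If $\phi_j$ attains its minimum at such a component $V$, it therefore attains it at every neighbor of $V$. The graph is connected, so $\phi_j$ attains its minimum at $Z_1$ or at $Z_2$.

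Let $\lambda = \min_{j,V} \phi_j(V)$. By the above, we can fix $i \in \{1,2\}$ such that $\phi_j(Z_i) = \lambda$ for at least one $j$. In particular, $\lambda$ is an integer.

\smallskip
\emph{Step 4: reduction modulo $t$.} Consider the function
$$G = \sum_j t^{-\lambda - jc_i}\, \eta_j, \quad \text{so that} \quad G(\xi) = t^{-\lambda} F(t^{-c_i} \cdot \xi).$$
Its $j$-th summand has order $\phi_j(Z_i) - \lambda \geqslant 0$ along $Z_i$. Thus, $G$ is regular on $\cT_i$, and its restriction to the special fiber is
$$f = \sum_{j \,:\, \phi_j(Z_i) = \lambda} f_j(z)\, w^j,$$
where the $f_j$ are nonzero Laurent polynomials. By the choice of $i$, we have $f \neq 0$.

Let $j$ be such that $\phi_j(Z_i) = \lambda$. The $j$-th summand of $G$ is $t^{-o_j(Z_i)}\eta_j$, and its divisor on $\cD$ is $H_j + \sum_V (o_j(V) - o_j(Z_i))V$. Since $\phi_j(V) \geqslant \phi_j(Z_i)$ for all $V$, we have
$$o_j(V) - o_j(Z_i) \geqslant j\big(\psi(V) - \psi(Z_i)\big).$$
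Applying this to the two neighbors of $Z_i$ and restricting to $Z_i$, we find that
$$\ord_0 f_j \geqslant -\alpha_i j \quad \text{and} \quad \ord_\infty f_j \geqslant (\alpha_i - b_i) j.$$
In other words, every monomial of $f$ satisfies the equivalent conditions in \eqref{eq.window}.

Finally, the completion of $\cT_i$ along $\xi_{i,k}$ is given by a power series ring in two variables over $A$. The terms of degree less than $m_i$ in the expansion of $G$ vanish over $K$. Hence they vanish over $A$, and also modulo $t$. So $f$ has multiplicity at least $m_i$ at the points $(z', w') = (k,1)$ for $1 \leqslant k \leqslant r_i$. Lemma \ref{lem.triangle}, applied in the coordinates $(z', w')$, now contradicts \eqref{eq.toolarge}.
\end{proof}

We pass from the tangent bundle to the abelian surface by the usual deformation to the normal cone. For a curve $D$ of genus $2$, let $J = \Pic^1(D)$ and let $\Theta \subseteq J$ be the natural copy of $D$. By adjunction, $\OO_J(\Theta)|_\Theta \cong \omega_D$.

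\begin{lemma} \label{lem.cone}
Let $D$, $N$, $m_i$ and $P_{i,k}$ satisfy the conclusion of Lemma \ref{lem.graph}. Then there are distinct points $Q_{i,k} \in J$ such that no nonzero section of $\OO_J(N\Theta)$ has multiplicity at least $m_i$ at $Q_{i,k}$ for all $i$ and $k$.
\end{lemma}

\begin{proof}
Let $\cV$ be the complement of the zero section in the total space of $\OO_J(-\Theta)$. Sections of $\OO_J(j\Theta)$ are functions on $\cV$. In particular, a section $\vartheta$ defining $\Theta$ gives a morphism $\vartheta \colon \cV \to \CC$, which is smooth because $\Theta$ is smooth. Its fiber $\cV_0$ over $0$ is $T_D^\times$. For $c \neq 0$, the fiber $\cV_c$ projects isomorphically onto $J \setminus \Theta$.

For $0 \leqslant j \leqslant N$, choose sections $\sigma_{j,\nu} \in H^0(J, \OO_J(j\Theta))$ whose restrictions to $\Theta$ form a basis for the image of the restriction map to $H^0(D, \omega_D^j)$. Then the products $\vartheta^{N-j}\sigma_{j,\nu}$ form a basis of $H^0(J, \OO_J(N\Theta))$. On $\cV_c$ with $c \neq 0$, the functions $\sigma_{j,\nu}$ are nonzero constant multiples of these products. On $\cV_0$, they are linearly independent elements of $R_N(D)$.

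Choose local analytic sections $c \mapsto P_{i,k}(c)$ of the morphism $\vartheta$ through the points $P_{i,k}$. Consider the matrix whose columns list the jets of order $m_i - 1$ of the functions $\sigma_{j,\nu}|_{\cV_c}$ at the points $P_{i,k}(c)$. It depends holomorphically on $c$, and its columns are independent for $c = 0$. They remain independent for small $c \neq 0$, and we take $Q_{i,k}$ to be the image of $P_{i,k}(c)$ in $J$.
\end{proof}

We can now prove the nefness criterion. Recall that a very general principally polarized abelian surface is the Jacobian of a very general curve of genus $2$.

\begin{theorem} \label{thm.abelian}
Let $r_1, r_2$ be positive integers, and let $\mu_1, \mu_2 \in (0,1)$ satisfy $r_1\mu_1^2 + r_2\mu_2^2 = 2$. Suppose that there are $\alpha_1, \alpha_2 > 0$ with $\alpha_1 + \alpha_2 < 1$ such that each $\alpha_i$ is congruent modulo $\ZZ$ to $r_i\mu_i$ or to $r_i\mu_i^2 - r_i\mu_i$. Then, on the blow-up of a very general principally polarized abelian surface $(J,\Theta)$ at $r_1 + r_2$ very general points, the class
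$$L = \Theta - \mu_1 \sum_{k=1}^{r_1} E_{1,k} - \mu_2 \sum_{k=1}^{r_2} E_{2,k}$$
is nef.
\end{theorem}

\begin{proof}
Let $B$ be the variety parametrizing a squarefree binary sextic, which defines a curve $D$ of genus $2$, together with distinct points $Q_{i,k} \in J = \Pic^1(D)$. It is irreducible. For positive integers $N, m_1, m_2$, let $U(N,m_1,m_2) \subseteq B$ be the locus where no nonzero section of $\OO_J(N\Theta)$ has multiplicity at least $m_i$ at every $Q_{i,k}$. This locus is Zariski open, by semicontinuity.

We claim that $U(N,m_1,m_2)$ is nonempty whenever $m_1 > N\mu_1$ and $m_2 > N\mu_2$. Set $b_i = r_i\mu_i^2$ and $W_i = r_i\mu_i$. Then
$$b_1 + b_2 = 2, \qquad W_i > b_i, \qquad \frac{W_i}{r_i} = \frac{b_i}{W_i} = \mu_i < \frac{m_i}{N}.$$
By hypothesis, $W_i = \alpha_i + q_i$ or $W_i = b_i - \alpha_i + q_i$ for some integer $q_i$. Replace $\alpha_i$ and $b_i$ by nearby rational numbers, keeping $b_1 + b_2 = 2$, and redefine $W_i$ by the same formula with the same $q_i$. If the change is small enough, then the positivity of $\alpha_i$ and $b_i$, the inequalities $\alpha_1 + \alpha_2 < 1$ and $W_i > b_i$, and \eqref{eq.toolarge} all continue to hold. The claim now follows from Lemmas \ref{lem.graph} and \ref{lem.cone}.

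Take a point of $B$ that lies in all of these countably many dense open sets, and suppose that $L \cdot \Gamma < 0$ for some curve $\Gamma$ on the corresponding blow-up. We have $L^2 = 0$ and $L \cdot \Theta = 2$. Hence, for small $\epsilon > 0$,
$$(L - \epsilon\Gamma)^2 = -2\epsilon\, L \cdot \Gamma + \epsilon^2\, \Gamma^2 > 0 \quad \text{and} \quad (L - \epsilon\Gamma) \cdot \Theta > 0.$$
As $\Theta$ is nef, the class $L - \epsilon\Gamma$ is big by Riemann--Roch, and so $L$ is big. The big cone is open. Thus, $L$ remains big when $\mu_1$ and $\mu_2$ are replaced by slightly larger rational numbers, and some multiple of the resulting divisor has a nonzero section. This is a section of some $\OO_J(N\Theta)$ with multiplicity at least $m_i > N\mu_i$ at every $Q_{i,k}$, contrary to our choice of the point of $B$.
\end{proof}

\begin{lemma} \label{lem.four}
The assertion $\Nf(2,g)$ holds for $g = 5, 6, 7, 8$.
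\end{lemma}

\begin{proof}
Set $a = \sqrt g - 1$, so that $1 < a < 2$ and $g - 2 = a^2 + 2a - 1$. By \eqref{eq.genus2},
$$\frac1a \left( L_{\sqrt g} - \sum_{k=1}^{g-2} E_k \right) = \Theta - \left(1 - \frac1a\right) E_0 - \frac1a \sum_{k=1}^{g-2} E_k.$$
Any point of $\Pic^1(D)$ can be carried to $[\omega_D] \in \Pic^2(D)$ by a translation, and translations preserve the theta class. Hence, it is enough to check the hypotheses of Theorem \ref{thm.abelian} for
$$r_1 = 1, \qquad \mu_1 = 1 - \frac1a, \qquad r_2 = a^2 + 2a - 1, \qquad \mu_2 = \frac1a.$$
We have $\mu_1, \mu_2 \in (0,1)$ and $\mu_1^2 + r_2\mu_2^2 = 2$. In particular, $b = r_2\mu_2^2$ satisfies $1 < b < 2$. Take $\alpha_1 = \mu_1$. It remains to find $\alpha_2$ in one of the two permitted congruence classes such that $0 < \alpha_2 < 1/a$.

If $g = 5$ or $6$, then $a < 3/2$, and we take
$$\alpha_2 = r_2\mu_2^2 - r_2\mu_2 + 1 = 1 - (a-1)b.$$
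This is positive because $a - 1 < 1/2$ and $b < 2$. Since $b > 1/a$, it is less than $1 - (a-1)/a = 1/a$.

If $g = 7$ or $8$, then $a \geqslant \sqrt7 - 1 > (1+\sqrt5)/2$, and we take
$$\alpha_2 = r_2\mu_2 - 3 = \frac{a^2 - a - 1}{a}.$$
The numerator is positive because $a > (1+\sqrt5)/2$, and it is less than $1$ because $a < 2$.
\end{proof}

Combining Lemma \ref{lem.four} with the cases that come from the plane, we obtain Kouvidakis' Conjecture in every genus.

\begin{theorem} \label{thm.main}
Let $C$ be a very general curve of genus $g \geqslant 4$. Then $\tau(C) = \sqrt g$.
\end{theorem}

\begin{proof}
We first observe that $\Nf(2,g)$ holds for every $g \geqslant 4$. For $5 \leqslant g \leqslant 8$, this is Lemma \ref{lem.four}. For the other values of $g$, it suffices by Lemma \ref{lem.reduction} to know $\Nf(0,g)$. The symmetric square of $\PP^1$ is $\PP^2$, where $L_s = sH$ for the class $H$ of a line. So $\Nf(0,g)$ says that $\sqrt g\, H - E_1 - \dots - E_g$ is nef for $g$ very general points of $\PP^2$. For $g = 4$ and $g = 9$, this follows by specializing to the base points of a general pencil of conics or cubics. For $g \geqslant 10$, it follows from Nagata's inequality \cite{OAI26} (see also \cite[Theorem 1.2]{Ito26}), which states that the multiplicities of a plane curve of degree $d$ at $g$ very general points add up to less than $d\sqrt g$.

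Repeated use of Lemma \ref{lem.reduction} now gives $\Nf(g,g)$, that is, $\tau(C) \leqslant \sqrt g$. The reverse inequality holds because $L_s^2 = s^2 - g$.
\end{proof}

\begin{corollary} \label{cor.cone}
Let $C$ be a very general curve of genus $g \geqslant 4$. Then the nef cone of $C^{(2)}$ is spanned by
$$(g-1)x + \delta/2 \quad \text{and} \quad (\sqrt g + 1)x - \delta/2,$$
and the diagonal is the only irreducible curve on $C^{(2)}$ with negative self-intersection.
\end{corollary}

\begin{proof}
Let $\Gamma$ be an irreducible curve other than the diagonal. Write its class as $nx + \gamma(x - \delta/2)$, so that $n = \Gamma \cdot x > 0$. We have
$$0 \leqslant \Gamma \cdot \delta = 2(n + g\gamma) \quad \text{and} \quad 0 \leqslant \Gamma \cdot L_{\sqrt g} = \sqrt g\, n - g\gamma.$$
Thus $-n/g \leqslant \gamma \leqslant n/\sqrt g$, and so $\Gamma^2 = n^2 - g\gamma^2 \geqslant 0$.

The class $(g-1)x + \delta/2$ has degree $g(n+\gamma) > 0$ on $\Gamma$ and degree $0$ on the diagonal. Hence it is nef and not ample. The same is true of $L_{\sqrt g}$, which has square zero. As $N^1(C^{(2)})_\RR$ has dimension two, these classes span the nef cone.
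\end{proof}

\begin{remark}
By openness of ampleness, Theorem \ref{thm.main} shows that for each fixed $s > \sqrt g$ the class $L_s$ is ample for a \emph{general} curve of genus $g$. We do not know whether the equality $\tau(C) = \sqrt g$ itself holds on a Zariski open set when $g \geqslant 5$. In our argument, the degeneration in Lemma \ref{lem.graph} changes with $(N, m_1, m_2)$.
\end{remark}

\section{Seshadri constants beyond genus two} \label{sec.Seshadri}

We now turn to Conjecture \ref{conj.R}. It is the case $h = g-1$ of the following question.

\begin{question} \label{ques.Seshadri}
Let $0 \leqslant h < g$ and let $D$ be a very general curve of genus $h$. Is $L_{\sqrt g}$ nef on $D^{(2)}$, with $\varepsilon_{g-h}(D^{(2)}, L_{\sqrt g}) = 1$?
\end{question}

The next two examples show that some restrictions on $h$ and $g$ are needed.

\begin{example} \label{ex.plane}
Let $h = 0$. For $g = 5, 6, 7, 8$, the classical values of $\varepsilon_g(\PP^2, H)$ are $2/5$, $2/5$, $3/8$ and $6/17$. Each is less than $1/\sqrt g$, so the answer to Question \ref{ques.Seshadri} is negative. For instance, when $g = 5$, the conic through the five points has degree $2\sqrt5 - 5 < 0$ with respect to $\sqrt5\, H - E_1 - \dots - E_5$.
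\end{example}

\begin{example}
Let $h = 2$ and $g = 3$. By \eqref{eq.genus2}, we have $L_{\sqrt3} \cdot E_0 = \sqrt3 - 2 < 0$, so $L_{\sqrt3}$ is not nef.
\end{example}

For $h \geqslant 2$, the second example is the only exception.

\begin{theorem} \label{thm.Seshadri}
Let $g \geqslant 4$, and let $D$ be a very general curve of genus $h$, where $2 \leqslant h < g$. Then $L_{\sqrt g}$ is nef on $D^{(2)}$ and
$$\varepsilon_{g-h}\big(D^{(2)}, L_{\sqrt g}\big) = 1.$$
In particular, Conjecture \ref{conj.R} holds.
\end{theorem}

\begin{proof}
We saw in the proof of Theorem \ref{thm.main} that $\Nf(2,g)$ holds. By Lemma \ref{lem.reduction}, so does $\Nf(h,g)$. Therefore $L_{\sqrt g}$ is nef, and its Seshadri constant $\varepsilon$ at $g-h$ very general points is at least $1$. On the other hand, a nef class has nonnegative square, so
$$0 \leqslant \left( L_{\sqrt g} - \varepsilon \sum_{k=1}^{g-h} E_k \right)^2 = (g-h)(1 - \varepsilon^2).$$
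Hence $\varepsilon = 1$.
\end{proof}

In genus $2$, the polarization can also be varied.

\begin{corollary}
Let $r \in \{3,4,5,6\}$. There is an open interval $I$ containing $\sqrt{r+2}$ such that, for a very general curve $D$ of genus $2$ and all $s \in I$,
$$\varepsilon_r\big(D^{(2)}, L_s\big) = \sqrt{\frac{s^2-2}{r}}.$$
\end{corollary}

\begin{proof}
The right hand side is an upper bound, since $L_s^2 = s^2 - 2$. By \eqref{eq.genus2}, equality will follow if Theorem \ref{thm.abelian} applies to
$$r_1 = 1, \qquad \mu_1 = \frac{s-2}{s-1}, \qquad r_2 = r, \qquad \mu_2 = \frac{1}{s-1}\sqrt{\frac{s^2-2}{r}}.$$
These numbers satisfy $\mu_1^2 + r\mu_2^2 = 2$ for every $s > 2$. As in Lemma \ref{lem.four}, let $\alpha_1 = \mu_1$, and let $\alpha_2 = r\mu_2^2 - r\mu_2 + 1$ if $r \leqslant 4$ and $\alpha_2 = r\mu_2 - 3$ if $r \geqslant 5$. The remaining hypotheses of Theorem \ref{thm.abelian} are strict inequalities. They hold at $s = \sqrt{r+2}$ by the proof of Lemma \ref{lem.four}, and hence on an open interval $I$ around that value. A very general choice of the curve and the points works for all rational $s \in I$ at once. It then works for all $s \in I$, because the nef cone is closed.
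\end{proof}

\begin{remark}
For $g \geqslant 4$, the only cases of Question \ref{ques.Seshadri} that we leave undecided are $h = 1$ and $5 \leqslant g \leqslant 8$. They concern four to seven very general points on the symmetric square of an elliptic curve, and they are not needed for Conjecture \ref{conj.K} or Conjecture \ref{conj.R}.
\end{remark}

\end{document}
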